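\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[linktocpage=true]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fl}{\mathfrak l}
\newcommand{\p}{\mathfrak p}
\newcommand{\m}{\mathfrak m}
\newcommand{\OO}{\mathcal O}
\newcommand{\B}{\mathcal B}
\newcommand{\D}{D(2|1;\zeta)}
\newcommand{\la}{\lambda}
\newcommand{\ve}{\varepsilon}
\newcommand{\ii}{\mathrm i}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
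\newcommand{\End}{\operatorname{End}}

\title[Characters of exceptional Lie superalgebras]
{Blocks and characters of exceptional Lie superalgebras at arbitrary weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We establish a Kazhdan--Lusztig theory for the BGG category $\OO$ of the exceptional Lie superalgebras $\D$, $G(3)$ and $F(3|1)$, for all parameters and all highest weights. The irreducible characters are given by the dual canonical basis of an explicit bar involution. In particular, this solves the irreducible character problem for $F(3|1)$. We also show that the Jantzen filtration of every Verma module is its radical filtration, and that the finite truncations of every block are Koszul.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{}
The basic Lie superalgebras in Kac's list \cite{Kac77} consist of the general linear series, the ortho-symplectic series, and three exceptional members: $\D$, $G(3)$ and $F(3|1)$, the last also written $F(4)$. For the two series, irreducible characters in the BGG category $\OO$ are governed by canonical bases. Brundan's conjecture \cite{Br03} for $\mathfrak{gl}(m|n)$ was proved in \cite{CLW15,BLW17} and extended to arbitrary weights in \cite{CMW14}. The ortho-symplectic case was settled for integer and half-integer weights in \cite{BW18,Ba17}.

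\subsection{}
These methods do not reach the exceptional case, where super duality \cite{CKW15} leads to Kac--Moody characters that are themselves unknown. For $\D$ and $G(3)$ the tilting characters have instead been computed family by family, by Cheng and Wang for integral weights \cite{CW1,CW2} and by Chen, Cheng and Luo for non-integral weights \cite{CCL1,CCL2}. For $F(3|1)$, the results we know of concern special classes: strongly typical blocks \cite{Gor02}, finite-dimensional modules \cite{Ma14}, and certain parabolic Verma modules \cite{SZ16}.

In \cite[\S1.4]{CW1}, Cheng and Wang ask for a Kazhdan--Lusztig theory behind their formulas, for a Koszul grading, and for the Jantzen filtration of Verma modules.

\subsection{}
This paper treats these questions for all three exceptional Lie superalgebras at once, with no condition on the weight. We define a bar involution as a product of explicit operators indexed by positive roots. Our main result, Theorem~\ref{thm:main}, states that its dual canonical basis gives the irreducible characters. The same polynomials give the Jantzen layers of Verma modules, which are semisimple, and the groups $\Ext^k(M_x,L_y)$. Every finite truncation of a block is Koszul.

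For $F(3|1)$ the character formula is new. For $\D$ and $G(3)$ it replaces the lists of \cite{CW1,CW2,CCL1,CCL2} by a single rule and refines them to graded multiplicities. Those lists are not used in the proof.

\subsection{}
We first show that the deformation of a block is graded, by a rigidity argument in rank two, and we reduce to real parameters. We then prove Hodge--Riemann relations for the Shapovalov form by induction. The Casimir element factors through the first two differentials of a projective resolution of a Verma module, and this provides the induction step. A vanishing theorem for extensions between Verma modules plays the role of the weak Lefschetz theorem. One remaining signature is found by crossing walls.

\subsection{}
Several ideas are borrowed. Deforming $\OO$ and localizing in small codimension go back to \cite{Ja79,AJS94,Fi08}. Twisted Verma modules are those of \cite{Ar97,AL03}, and Lemma~\ref{lem:norm} uses the polynomial continuation of \cite{Mat00}. The form of the bar involution follows \cite{Br03} and Dyer's formula for $R$-polynomials \cite{Dy93}. Proving Hodge--Riemann relations by factoring a Lefschetz operator is the method of Elias and Williamson \cite{EW14}, and Theorem~\ref{thm:HR} is modelled on \cite{Wi16}. Signatures of Shapovalov forms were computed by wall-crossing in \cite{Ye05}. Proposition~\ref{prop:van} is an analogue of the perversity of standard objects in \cite{AR16}.

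\subsection{}
One would like a single theorem of this kind for all basic Lie superalgebras. We do not obtain it. The obstacle is the combinatorial Lemma~\ref{lem:path}, which we have not been able to extend to $\mathfrak{osp}(m|2n)$ in general.

\subsection{}
Section~\ref{sec:pre} fixes notation. In Section~\ref{sec:blocks} we describe the blocks and state the main theorem. Section~\ref{sec:red} constructs the grading and reduces to real parameters. Section~\ref{sec:sign} contains a sign formula and the vanishing theorem, and Section~\ref{sec:char} completes the proof.

\section{Preliminaries}\label{sec:pre}

We write $\ii=\sqrt{-1}$. The symbol $[y\perp\gamma]$ is $1$ if $(y,\gamma)=0$ and $0$ otherwise.

\subsection{The exceptional Lie superalgebras}
Let $\g$ be $\D$, $G(3)$ or $F(3|1)$. Since $\D\cong D(2|1;\zeta^{-1})\cong D(2|1;-1-\zeta)$, we assume throughout that $\zeta\notin\Q_{<0}$. We have $\g_{\bar0}=\mathfrak{sl}_2\oplus\fk$ and $\g_{\bar1}=\C^2\otimes U$, where $\fk=\mathfrak{sl}_2\oplus\mathfrak{sl}_2$, $G_2$, $\mathfrak{so}_7$ and $\dim U=4,7,8$, respectively. The standard positive roots are those of $\fk$, the even root $2\delta$, and the odd roots $\delta+\mu$ with $\mu$ a weight of $U$. We normalize the invariant form by
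\[
(\delta,\delta)=-1,\qquad(\mu,\mu)=1\quad\text{for all weights $\mu\ne0$ of $U$}.
\]
Let $\h$ be the Cartan subalgebra, $\rho$ the Weyl vector, and $E$ the real span of the roots. We write $y_\delta$ for the coefficient of $\delta$ in $y\in\h^*$, and $x\le y$ if $y-x$ is a sum of positive roots. By the \emph{real case} we mean that the weights considered lie in $E$ and, for $\D$, that $\zeta>0$. The form is then positive definite on the real span of the roots of $\fk$.

Let $\Sigma$ be the set of indivisible positive roots. For $\beta\in\Sigma$ put $\ve(\beta)=1$ if $\beta$ is even, $\ve(\beta)=-1$ if $\beta$ is isotropic, and $\ve(\beta)=0$ for the root $\beta=\delta$ of $G(3)$. Thus $\ve(\beta)$ is the number of even roots minus the number of odd roots on the ray of $\beta$.

For non-isotropic $\beta\in\Sigma$ put $n_\beta(y)=2(y,\beta)/(\beta,\beta)$. We call $\beta$ \emph{integral} for $y$ if $n_\beta(y)$ is an integer, required to be odd when $\beta$ is odd. If moreover $n_\beta(y)>0$, we call $\beta$ \emph{active} for $y$ and put $y^\beta=s_\beta y$. An isotropic $\beta\in\Sigma$ is \emph{active} for $y$ if $(y,\beta)=0$, and then $y^\beta=y-\beta$.

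\subsection{Chambers}
The roots cut the real dual of $E$ into chambers $C$, which correspond to positive systems $\Psi_C$. Let $C_+$ be the standard chamber and $\Sigma(C)=\Sigma\setminus\Psi_C$. We write $C\xrightarrow{\beta}C'$ if $\Sigma(C')=\Sigma(C)\sqcup\{\beta\}$; then $\beta$ is simple in $\Psi_C$. A \emph{gallery} is a sequence of such steps. A gallery from $C_+$ to $-C_+$ lists $\Sigma$ in a convex order $\beta_1,\dots,\beta_N$. Put
\[
\kappa^C(y)=\sum_{\gamma\in\Sigma(C)}\ve(\gamma)[y\perp\gamma],\qquad\kappa(y)=\kappa^{-C_+}(y).
\]

\begin{lem}\label{lem:inv}
Let $\beta$ be simple in $\Psi_C$ and active for $y$. For any function $f$, the sum $\sum_{\gamma\in\Psi_C\setminus\R\beta}(-1)^{|\gamma|}f((y,\gamma))$ is unchanged when $y$ is replaced by $y^\beta$. In particular, $\kappa(y^\beta)=\kappa(y)$.
\end{lem}

\begin{proof}
If $\beta$ is not isotropic, $s_\beta$ permutes the roots in the sum and preserves parity. Let $\beta$ be isotropic. The terms with $(\gamma,\beta)=0$ do not change. The root spaces with a given nonzero value of $(\gamma,\beta)$ form a sum of typical $\mathfrak{gl}(1|1)$-modules. So these roots fall into pairs $\gamma,\gamma+\beta$ of opposite parity, and their terms cancel for both $y$ and $y^\beta$.
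\end{proof}

\subsection{BGG category $\OO$ and its deformation}
Let $M_y$, $L_y$, $P_y$ and $T_y$ be the Verma, irreducible, projective and tilting modules in $\OO$ attached to the highest weight $y-\rho$. We ignore parity shifts.

Define $h_\beta\in\h$ by $y(h_\beta)=(y,\beta)$. Choose Chevalley generators with $[e_i,f_i]=h_{\alpha_i}$. Let $\sigma$ be the anti-involution of $U(\g)$ that fixes $\h$ and exchanges $e_i$ and $f_i$.

Let $R$ be the polynomial ring on a basis of $E$, with $E$ in degree $2$. Let $S$ be its completion at the origin, $\m$ the maximal ideal of $S$, and $Q$ the fraction field. Coefficients are complex in general and real in the real case. Let $\tau$ be the $S$-valued weight with $(\tau,\beta)=\beta$ for all roots $\beta$. Denote by $M(y)$ the Verma module over $S$ of highest weight $y+\tau-\rho$, with generator $v_y$ and Shapovalov form $\langle\ ,\ \rangle$, where $\langle v_y,v_y\rangle=1$. Let $M^*(y)\subset M(y)\otimes Q$ be the dual lattice.

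We use the determinant formula \cite{Gor04}, \cite[Chapter 10]{Mu12} in the following form. On each weight space of $M(y)$, the determinant of the form is a unit times
\begin{equation}\label{eq:det}
\prod_{\beta\text{ active for }y}\beta^{d_\beta}.
\end{equation}
Here $d_\beta$ is the multiplicity of that weight in $\ch M_{y^\beta}$ if $\beta$ is not isotropic, and in $\ch M_{y^\beta}/(1+e^{-\beta})$ if it is. In particular $M(y)\otimes Q$ is irreducible.

Fix $\xi\in\h^*$ with $(\xi,\beta)\in\Z_{>0}$ for all positive roots $\beta$. The specialization $\tau\mapsto t\xi$ defines the Jantzen filtration $M_y=M_y^0\supset M_y^1\supset\cdots$.

\subsection{Levi subalgebras of rank two}

\begin{lem}\label{lem:rk2}
Let $\fl$ be a Levi subalgebra whose roots span a plane. Then every Verma module of $\fl$ is multiplicity-free.
\end{lem}

\begin{proof}
The statement does not depend on the Borel subalgebra. It is clear for a product of two algebras of rank one, and classical for Lie algebras \cite{Ja79}. The types $\mathfrak{sl}(2|1)$ and $\mathfrak{osp}(3|2)$ remain. Write $M^0,L^0$ for Verma and irreducible $\fl_{\bar0}$-modules, with $\rho_{\bar0}$-shifted labels. Then
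\[
\ch M_y=\sum_{\eta\in\Xi}\ch M^0_{y+\eta},\qquad
\Xi=\Big\{\tfrac12\sum_{\beta>0\text{ odd}}\pm\beta\Big\},
\]
and $L_x$ has $L^0_{x+\rho_{\bar1}}$ as a constituent.

For $\mathfrak{sl}(2|1)$, with even root $\alpha$, only $M^0_{y\pm\alpha/2}$ can share a constituent. This happens only if $(y,\alpha)=0$, and the constituent is then infinite-dimensional. A repeated $L_x$ would restrict to this constituent alone. The odd part would then act on it by zero, which is absurd.

For $\mathfrak{osp}(3|2)$ use coordinates along $\delta,\epsilon$, and simple roots $\delta-\epsilon,\epsilon$. Then
\[
\Xi=\{(\pm\tfrac32,0),(\pm\tfrac12,0),(\pm\tfrac12,\pm1)\},\qquad\rho_{\bar1}=(\tfrac32,0).
\]
Suppose $[M_y:L_x]\ge2$. Either $y=(\pm x_1,\pm x_2)$, or both weights are atypical, so that $x_1=\pm x_2$ and $y_1=\pm y_2$. Two elements of $y+\Xi$ must arise from $x+\rho_{\bar1}$ by changing signs of coordinates that are negative and integral for $\fl_{\bar0}$.

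If they differ in the first coordinate, then $x_1=-\frac52$ and $y_1=\pm\frac12$. Hence $x_2=\pm\frac52$ and $y_2=\pm\frac12$, which is incompatible with $\Xi$. So they differ in the second coordinate only. Then $(x_2,y_2)$ is $(-\frac12,\pm\frac12)$ or $(-1,0)$, and $\pm y_1\in\{x_1+1,x_1+2\}$. This leaves $x=(-\frac12,-\frac12)$, $(-1,-1)$ and $(-1,-\frac12)$.

None of these is orthogonal to $\delta-\epsilon$. The odd reflection in this root therefore shows that $L_x$ also contains $L^0_{x+(1/2,1)}$. The label $x+(\frac12,1)$ has no negative integral coordinate, so this constituent occurs at most once in $M_y$. This is a contradiction.
\end{proof}

\section{Classification of blocks and the main theorem}\label{sec:blocks}

\subsection{Blocks}
Let $W_\la$ be generated by the reflections in the roots that are integral for $\la$. These roots depend only on $\la$ modulo the root lattice. We identify a block with its set of highest weights. The next description is known for $\D$ and $G(3)$ \cite{CW1,CW2,CCL1,CCL2}; see \cite{Gor20} for a general discussion. We include the short uniform proof.

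\begin{thm}\label{thm:blocks}
The block of $\la$ is $W_\la\la$ if $\la$ is typical. It is $W_\la(\la+\Z\alpha)$ if $(\la,\alpha)=0$ for an isotropic root $\alpha$.
\end{thm}

\begin{proof}
By the sum formula deduced from \eqref{eq:det}, the blocks are the classes of the equivalence relation generated by $y\sim y^\beta$. The stated sets are connected under this relation. They are closed under it because of the following fact.
\begin{itemize}
\item[$(*)$] Two isotropic roots $\delta+\mu\ne\delta+\mu'$ orthogonal to $y$ are exchanged, up to sign, by a reflection in $W_y$ that fixes $y$.
\end{itemize}
Indeed, if $\mu-\mu'$ is proportional to a root of $\fk$, we use that root. Otherwise $\g\ne G(3)$ and $\mu'=-\mu$, and we use $2\delta$.
\end{proof}

\subsection{The bar involution}
Consider the formal sums $\sum c_xm_x$, with $c_x\in\Z[v^{\pm1}]$, that are supported on a finite union of sets $\{x\mid x\le y\}$. For $\beta\in\Sigma$ define an operator $R_\beta$ on them by
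\[
v^{\ve(\beta)[y\perp\beta]}R_\beta m_y=
\begin{cases}
m_y+(v^{-1}-v)\,m_{s_\beta y},&\beta\text{ active, non-isotropic},\\
m_y+(v^{-1}-v)\sum_{k\ge1}(-v)^{k-1}m_{y-k\beta},&\beta\text{ active, isotropic},\\
m_y,&\text{otherwise}.
\end{cases}
\]
Choose a convex order on $\Sigma$, and define a map that is antilinear for $v\mapsto v^{-1}$ by
\begin{equation}\label{eq:bar}
\overline{m_y}=v^{\kappa(y)}R_{\beta_1}R_{\beta_2}\cdots R_{\beta_N}m_y.
\end{equation}

A subset $I$ of a block $\B$ is \emph{convex} if $x\le z\le y$ with $x,y\in I$ and $z\in\B$ implies $z\in I$. A finite convex $I$ determines a highest weight subquotient $\OO_I$ of $\OO$ whose simple objects are the $L_x$ with $x\in I$.

\begin{thm}\label{thm:main}
Let $\g$ be $\D$, $G(3)$ or $F(3|1)$. The map \eqref{eq:bar} is an involution and does not depend on the convex order. For each $y\in\h^*$ there is a unique bar-invariant element
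\[
\mathbf l_y=\sum_{x\le y}q_{x,y}(v)\,m_x,\qquad q_{y,y}=1,\quad q_{x,y}\in v\Z[v]\ \text{ for }x<y.
\]
Define $p_{x,y}$ by $m_y=\sum_xp_{x,y}(v)\,\mathbf l_x$. Then the following hold for all $x,y\in\h^*$.
\begin{enumerate}
\item We have $\ch L_y=\sum_xq_{x,y}(1)\ch M_x$, and
\[
[M_y:L_x]=(P_x:M_y)=(T_{-x}:M_{-y})=p_{x,y}(1).
\]
\item The Jantzen filtration of $M_y$ is its radical filtration, and
\[
p_{x,y}(v)=\sum_k[M_y^k/M_y^{k+1}:L_x]\,v^k.
\]
\item $q_{x,y}(v)=\sum_k(-v)^k\dim\Ext^k_\OO(M_x,L_y)$.
\item For every finite convex subset $I$ of a block, $\OO_I$ is the module category of a Koszul algebra.
\end{enumerate}
\end{thm}

Each $p_{x,y}$ is computed by a finite recursion on the interval $[x,y]$.

\begin{example}
If $(y,\alpha)=0$ for an isotropic $\alpha\in\Sigma$ and no root is integral for $y$, then $\mathbf l_y=\sum_{k\ge0}(-v)^km_{y-k\alpha}$. For $\D$ this is the formula for generic blocks in \cite{CCL1}.
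\end{example}

The rest of the paper proves Theorem~\ref{thm:main}.

\section{Reduction methods}\label{sec:red}

\subsection{Twisting functors}
Take a gallery from $C_+$ to $C$, crossing $\gamma_1,\dots,\gamma_j$, and root vectors $X_i\in\g_{\gamma_i}$. Put $\mathsf S_iM=M$ if $\gamma_i$ is isotropic, and $\mathsf S_iM=M[X_i^{-2}]/M$ otherwise. Let $\fl\oplus\mathfrak u$ be a parabolic subalgebra containing the Borel subalgebra of $C$, such that no $\gamma_i$ is a root of $\fl$. Define
\[
\mathcal I=\mathsf S_1\cdots\mathsf S_j\operatorname{Ind}_{\fl\oplus\mathfrak u}^\g .
\]
The root spaces on the rays of $\gamma_1,\dots,\gamma_i$ span a subalgebra $\mathfrak n_i$ of the opposite nilradical $\mathfrak u^-$, and $\mathfrak n_{i-1}$ is an ideal of $\mathfrak n_i$. The PBW theorem therefore gives
\[
\mathcal I(N)=\bigoplus X_1^{k_1}\cdots X_j^{k_j}u\otimes N.
\]
Here $k_i\in\{0,1\}$ for isotropic $\gamma_i$, $k_i<0$ otherwise, and $u$ runs over the monomials in the remaining root vectors of $\mathfrak u^-$. In particular $\mathcal I$ is exact.

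Let $M_\fl(y)$ be the Verma module of $\fl$ of highest weight $y+\tau-\rho_C$, where $\rho_C$ is the Weyl vector of $\Psi_C$. Put $M^C(y)=\mathcal I(M_\fl(y))$, which does not depend on $\fl$. It has free weight spaces and the same character as $M(y)$. Its highest weight vector is $X_1^{\pm1}\cdots X_j^{\pm1}\otimes v$, with exponent $+1$ exactly for the isotropic roots. Sending this vector to $v_y$ makes $M^C(y)$ a lattice in $M(y)\otimes Q$.

\begin{lem}\label{lem:twist}
\begin{enumerate}
\item Let $C\xrightarrow{\beta}C'$. If $\beta$ is not active for $y$, then $M^{C'}(y)=M^C(y)$. If it is active, then $M^C(y)\subset M^{C'}(y)$ and
\begin{equation}\label{eq:wall}
M^{C'}(y)/M^C(y)\cong M^C(y^\beta)/\beta M^{C'}(y^\beta).
\end{equation}
\item $M^{-C_+}(y)=M^*(y)$. At a prime of height one, $M^C(y)$ agrees with $M^*(y)$ if that prime is generated by a root in $\Sigma(C)$, and with $M(y)$ otherwise. In particular $M^C(y)$ does not depend on the gallery.
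\item If $C'$ is obtained from $C$ by crossing all walls of $\fl$, then $M^{C'}(y)=\mathcal I(M_\fl^*(y))$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Take $\fl$ of rank one with simple root $\beta$. Twisting by a root of $\fl$ commutes with induction, and it turns the opposite Verma module of $\fl$ into $M_\fl^*(y)$. So $M^{C'}(y)=\mathcal I(M_\fl^*(y))$.

Let $X\in\g_\beta$ and $Y=\sigma X$. Up to a constant factor, which is positive if $[X,Y]\in\R_{>0}h_\beta$, we have $XY^kv=a_kY^{k-1}v$. Here $a_1=\beta+(y,\beta)$ if $\beta$ is isotropic. Otherwise, with $n=n_\beta(y)$,
\begin{equation}\label{eq:ak}
a_k=\begin{cases}
k\big(\beta+\frac{n-k}2(\beta,\beta)\big),&\beta\text{ even},\\
\beta+\frac{n-k}2(\beta,\beta),&\beta\text{ odd},\ k\text{ odd},\\
-\frac k2(\beta,\beta),&\beta\text{ odd},\ k\text{ even}.
\end{cases}
\end{equation}
So $M_\fl^*(y)=M_\fl(y)$ unless $\beta$ is active. If it is active, put $n=1$ in the isotropic case. The quotient $M_\fl^*(y)/M_\fl(y)$ is then generated by $\beta^{-1}Y^nv$ and is isomorphic to $M_\fl(y^\beta)/\beta M_\fl^*(y^\beta)$. Now apply $\mathcal I$.

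(2) The lattice $M^{-C_+}(y)$ is $\g$-stable with highest weight space $Sv_y$, so it lies in $M^*(y)$. By (1) and \eqref{eq:det}, both lattices have the same index over $M(y)$ on each weight space. Hence they are equal. The remaining claims follow from (1), since a free lattice is the intersection of its localizations at primes of height one.

(3) Apply (2) to $\fl$, and commute twisting with induction.
\end{proof}

\subsection{A norm formula}
Let $C\xrightarrow{\beta}C'$ with $\beta$ active for $y$. The highest weight vector of the quotient \eqref{eq:wall} is $\beta^{-1}\theta$, where $\theta=X_1^{\pm1}\cdots X_j^{\pm1}\otimes Y^nv$.

\begin{lem}\label{lem:norm}
We have $\langle\theta,\theta\rangle\equiv\beta J$ modulo $\beta^2S_{(\beta)}$, where
\begin{equation}\label{eq:J}
J=c\prod_{\gamma\in\Sigma(C)}\left(\frac{(y+\tau,\gamma)}{(y^\beta+\tau,\gamma)}\right)^{\ve(\gamma)}
\end{equation}
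and $c\ne0$ is the value of $\langle Y^nv,Y^nv\rangle/\beta$ at $\beta=0$ in $M_\fl(y)$. Thus $J$ is a unit times a product of powers of roots, of total exponent
\begin{equation}\label{eq:a}
a=\kappa^C(y)-\kappa^C(y^\beta).
\end{equation}
\end{lem}

\begin{proof}
Work over $S_{(\beta)}$. By Lemma~\ref{lem:twist}(1), every intermediate module $M=\mathsf S_{i+1}\cdots\mathsf S_j\operatorname{Ind}M_\fl(y)$ is a Verma module for the $i$-th chamber. It contains a highest weight vector, with label $z=y$, and a vector that is singular modulo $\beta$, with label $z=y^\beta$. Let $u$ be either of them. We claim that $\mathsf S_iM$ has a contravariant form for which passing from $u$ to $X_i^{\pm1}u$ multiplies the norm by $(z+\tau,\gamma_i)^{-\ve(\gamma_i)}$, times a constant independent of $u$. For the second vector, norms are taken modulo $\beta^2$. The lemma follows from the claim by taking ratios.

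If $\gamma_i$ is isotropic, we keep the form, and the claim follows from $[\sigma X_i,X_i]\in\C h_{\gamma_i}$.

Otherwise let $F$ be the even root vector on the ray of $\gamma_i$, and write $[\sigma F,F]=\eta H$ with $H$ the coroot of the opposite root. Over $S_{(\beta)}$, the module $M$ is a direct sum of Verma modules for this $\mathfrak{sl}_2$ with nondegenerate forms on their generators over $Q$. For generators $w,w'$ of $H$-weight $m$,
\[
\langle F^kw,F^kw'\rangle=\eta^kk!\,m(m-1)\cdots(m-k+1)\langle w,w'\rangle.
\]
Define a form on $\mathsf S_iM$ by taking residues of the Gamma function continuation of this expression:
\[
\langle F^{-l}w,F^{-l}w'\rangle=\frac{(-1)^{l-1}\eta^{-l}\langle w,w'\rangle}{(l-1)!\,(m+1)\cdots(m+l)}\qquad(l\ge1).
\]
The matrix coefficients of a root vector in the basis $F^kw$ of $M[F^{-1}]$ are polynomials in $k$. The ratios of the norms are rational functions of $k$, the same ones for large positive $k$ and for negative $k$. Contravariance is thus a family of rational identities in $k$. They hold for $k\gg0$, so the new form is contravariant.

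We may change $u$ modulo $\beta M$ so that $(\sigma F)u=0$. This does not affect norms modulo $\beta^2$. Applying $F^{-1}$ then divides the norm by $\eta(m+1)$. For even $\gamma_i$, the factor $m+1$ is a constant times $(z+\tau,\gamma_i)$. For $\gamma_i=\delta$ in $G(3)$, write $X_i^{-1}u=F^{-1}X_iu$ with $F=X_i^2$. The vector $X_iu$ is killed by $\sigma F$ modulo $\beta$. Its norm is a constant times $m\langle u,u\rangle$, and its $H$-weight is $m-1$. The two factors $m$ cancel.
\end{proof}

\subsection{Truncated blocks}
Let $I$ be a finite convex subset of a block, and $\tilde I$ its convex hull for $\le$ in $\h^*$. Let $M(y)_{\tilde I}$ be the sum of the weight spaces of $M(y)$ with weights in $\tilde I+\tau-\rho$. Let $\tilde A$ be the $S$-algebra of operators on $\bigoplus_{y\in\tilde I}M(y)_{\tilde I}$ induced by $U(\g)$ between these weight spaces. It contains the weight projections $1_x$, and $\sigma$ acts on it by taking adjoints.

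By the PBW theorem and convexity, $\tilde A$ is spanned by the elements $u^-1_zu^+$, with $z\in\tilde I$ and $u^\pm$ monomials in positive and negative root vectors. They are linearly independent, as one sees by letting a relation act on $M(z)$ for a minimal $z$ occurring in it.

For $x\in I$ choose a primitive idempotent $e_x=\sigma(e_x)$ in $1_x\tilde A1_x$ that does not kill $L_x$. It exists because the corresponding idempotent modulo the radical is central and $\sigma$-invariant. Put $e=\sum_{x\in I}e_x$ and
\[
A=e\tilde Ae,\qquad\Delta^C(y)=eM^C(y)_{\tilde I},\qquad\Delta(y)=\Delta^{C_+}(y),\qquad\nabla(y)=\Delta^{-C_+}(y).
\]
The $S$-module $e_x\Delta(y)$ is free of rank $[M_y:L_x]$, and $A/\m A$ has module category $\OO_I$. The basis above shows that $A$ is split quasi-hereditary, with a filtration by ideals whose layers are the $\Delta(y)\otimes_S\Delta(y)$. Consequently \cite[\S4]{Ro08}, $\Ext^n_A(\Delta(x),\nabla(y))$ is $S$ if $n=0$ and $x=y$, and is zero otherwise. Convex subsets of $I$ give subquotients of $A$, with the same spaces $e_x\Delta^C(y)$.

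\subsection{Gradings}
A \emph{grading} on an $S$-module means a graded $R$-form. It defines semilinear automorphisms $\psi_q$ for $q\in\R_{>0}$, acting by $q^d$ in degree $d$. A submodule of a finitely generated graded module is graded if and only if it is stable under all $\psi_q$. The shift $\langle k\rangle$ raises degrees by $k$.

\begin{prop}\label{prop:grad}
There are gradings on $A$ and on all $\Delta^C(y)$ such that $e_x$ and $v_y$ have degree $0$, and such that $\sigma$, the forms and the inclusions of lattices are homogeneous. After multiplication by a unit, \eqref{eq:wall} gives a graded isomorphism
\begin{equation}\label{eq:grwall}
\Delta^{C'}(y)/\Delta^C(y)\cong\big(\Delta^C(y^\beta)/\beta\Delta^{C'}(y^\beta)\big)\langle a-1\rangle,
\end{equation}
with $a$ as in \eqref{eq:a}. Here modules with label outside $I$ are zero.
\end{prop}

\begin{proof}
Let $y$ be maximal in $I$, and assume the result for the quotient $A'$ of $A$ attached to $I\setminus\{y\}$. Put $H=\nabla(y)/\Delta(y)$. This is an $A'$-module with a perfect pairing $H\times H\to Q/S$. It has projective dimension at most one over $S$. Hence $H$ embeds in $\Omega=\bigoplus_\beta H_{(\beta)}$, and an element of $\Omega$ lies in $H$ if it lies in $H_\p$ for every prime $\p$ of height two.

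\emph{Step 1: a grading on $\Omega$.} By \eqref{eq:wall}, $H_{(\beta)}$ is the quotient of $\Delta(y^\beta)\otimes\operatorname{Frac}(S/\beta)$ by the radical of its form. It has a generator of norm $J/\beta$. Every unit of $S$ is a square up to sign. So we can rescale the generator by a unit to obtain $w_\beta$ of norm $J^0/\beta$, where $J^0$ is, up to sign, a product of powers of roots. Give $w_\beta$ the degree $a-1$. This defines operators $\psi_q$ on $\Omega$, compatible with $A'$ and with the pairing. Another choice of $C$ multiplies $w_\beta$ by a function whose square is homogeneous, and so gives the same operators.

\emph{Step 2: $H$ is stable under $\psi_q$.} It suffices to check this at each prime $\p$ of height two. Suppose that $\p$ contains at most one $\beta\in\Sigma$. After inverting all other roots, $H$ is the image of $\Delta(y^\beta)$ under $v_{y^\beta}\mapsto w_\beta$, and this image is stable.

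Otherwise $\p$ is generated by the roots in a plane, and it is fixed by $\psi_q$. These roots define a Levi subalgebra $\fl$, and we can choose $C$ so that the functor $\mathcal I$ is defined for $\fl$. Over the residue field of $\p$, Lemma~\ref{lem:twist} shows that $\mathcal I$ sends the canonical map $M_\fl(z)\to M_\fl^*(z)$ to the canonical map $M(z)\to M^*(z)$. Being exact, $\mathcal I$ sends irreducibles to irreducibles. By Lemma~\ref{lem:rk2}, $M(y)$ is multiplicity-free over this field.

Let $\hat S$ be the completion of $S_\p$, and use hats for base change to it. Let $\mathcal X$ be the set of $\hat A'$-submodules $K$ that span $\hat\Omega$, on which the pairing is perfect with values in $\operatorname{Frac}(\hat S)/\hat S$, and such that $fK$ is a cyclic $\hat S$-module for every primitive idempotent $f$. Multiplicity-freeness gives $\hat H\in\mathcal X$. The group of the $\psi_q$ acts on $\mathcal X$.

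We claim that $\mathcal X$ is finite. A module $K$ is determined by finitely many $fK$, and we can take these $f$ to be $\sigma$-invariant, as for the $e_x$. Let $g=(g_\beta)$ generate $fK$. Perfectness gives $\langle g,g\rangle=u/\prod\beta$, where $u$ is a unit and the product runs over the support of $f\hat\Omega$. Let $(r_\beta g_\beta)$ generate $fK'$ for some $K'\in\mathcal X$, with corresponding unit $u'$. Then $r_\beta^2\equiv u'/u$ modulo $\beta$. As $\hat S/\beta$ is a discrete valuation ring, $u'/u$ is a square in the residue field. By Hensel's lemma $u'/u=r^2$ in $\hat S$, and so $r_\beta=\pm r$. Thus $fK'$ is determined by finitely many signs, which proves the claim.

The divisible group $\R_{>0}$ acts trivially on any finite set. So $\hat H$ is stable, and hence so is $H_\p$. Therefore $H$ is graded.

\emph{Step 3: the gradings on $\nabla(y)$ and $A$.} For $x\ne y$ we have $e_x\Delta(y)\subset\m e_x\nabla(y)$, because $e_xL_y=0$. So a minimal homogeneous generating set of $e_xH$ lifts to a basis of $e_x\nabla(y)$. Its Gram matrix is $G=G_0+N$, where $G_0$ is homogeneous and $N$ has entries in $S$. The entries of $G^{-1}$ lie in $\m$. Iteration therefore gives a symmetric matrix $Z$ over $S$ with $2Z+ZG^{-1}Z=-N$. The change of basis $1+G^{-1}Z$ induces the identity on $e_xH$ and replaces $G$ by $G_0$.

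Declare the new basis homogeneous. Then $\Delta^C(y)$ is graded, being the preimage of the part of $H$ supported on the roots in $\Sigma(C)$, and \eqref{eq:grwall} holds. Finally, the kernel of $A\to A'$ is $\Delta(y)\otimes\Delta(y)=\Hom_S(\nabla(y),\Delta(y))$. Hence $A$ consists of all pairs in $A'\times\End_S\nabla(y)$ whose second entry preserves $\Delta(y)$ and induces the first on $H$. This subalgebra is stable under $\psi_q$.
\end{proof}

\subsection{Change of parameters}

\begin{prop}\label{prop:real}
It suffices to prove Theorem~\ref{thm:main} in the real case.
\end{prop}

\begin{proof}
Let $\B$ be the block of $\la$. Let $\la$ vary, and let $\zeta$ vary too if it is not rational, subject to two conditions. Each $n_\beta(\la)$ that is an integer stays fixed. If $\la$ is atypical, one chosen equation $(\la,\alpha)=0$ stays valid.

The solutions are parametrized by rational functions over $\Q$ of free coordinates $x_1,\dots,x_k$, one of which is $\zeta$ if $\zeta$ varies. When the form is rational, they form a rational affine subspace. When $\zeta\notin\Q$, the equation $(\la,\alpha)=0$ either holds identically or can be solved for a non-integral coordinate of $\la$.

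Let $s$ be an indeterminate. Replace each $x_i$ by $x_i+c_is$, where the $c_i\in\C$ are algebraically independent over $\Q(x_1,\dots,x_k)$. For $y\in\B$ put $y(s)=y+\la(s)-\la$. By Theorem~\ref{thm:blocks} and $(*)$, the weights $y(s)$ and $y$ have the same active roots and the same orthogonal roots. So the operators $R_\beta$ are unchanged. Moreover, each factor in \eqref{eq:ak} and \eqref{eq:J} is a unit of $S[[s]]$ or a unit times a root. The constructions above therefore apply over $S[[s]]$.

Run the proof of Proposition~\ref{prop:grad} with $\psi_q(s)=qs$, with $\psi_q$ trivial on $S$, and with all $w_\beta$ invariant. Steps 1 and 2 are unchanged. In addition, $H$ is generated by invariants. Indeed, an eigenvector in $H$ has the form $s^nh$, where $h$ is an invariant of $\Omega$ with only roots in its denominators. The element $h$ lies in $H_\p$ if $s\notin\p$. It also lies in $H_\p$ if $s\in\p$, since $\p$ then contains at most one element of $\Sigma$. So $h\in H$.

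Step 3 now shows by induction that the algebra, its standard modules and their forms over $S[[s]]$ are obtained by base change from their values at $s=0$.

Let $K$ be an algebraic closure of $\C((s))$. The elements $x_i+c_is$ are algebraically independent over $\Q$, so some field isomorphism $K\cong\C$ sends them to positive real numbers. Thus, after the field extension $\C\subset K$, the deformed algebra of $\OO_I$ becomes that of a truncated block in the real case. Multiplicities, Jantzen and radical filtrations, dimensions of extension groups and Koszulity are all unaffected by an extension of algebraically closed fields.
\end{proof}

\section{Signs and a vanishing theorem}\label{sec:sign}

From now on we are in the real case. We work over $\R$ with the graded $R$-forms of Proposition~\ref{prop:grad}, and regard the chambers as subsets of $E$.

\subsection{Signs}
For $x,y$ in one block put
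\[
\ell_C(y)=y_\delta+\tfrac12\sum_{\gamma\in\Psi_C}(-1)^{|\gamma|}\sgn(y,\gamma),\qquad
\ell=\ell_{C_+},\qquad\omega_{x,y}=\ii^{\,\ell(y)-\ell(x)}.
\]

\begin{lem}\label{lem:sign}
In Lemma~\ref{lem:norm}, the sign of $J$ on the wall between $C$ and $C'$, near the origin, is $\omega_{y^\beta,y}\,\ii^{-a-1}$. Consequently $e_x\Delta(y)$ lives in degrees congruent to $\ell(y)-\ell(x)$ modulo $2$.
\end{lem}

\begin{proof}
We first check that $[X,\sigma X]\in\R_{>0}h_\beta$ for every real root vector $X$ of a positive root $\beta$. This says that $G(X,X')=(X,\sigma X')$ is positive on $X$. The form $G$ is contravariant for $\fk$ and positive on the simple root vectors. So it is positive definite on the real forms of $\fk$ and of the irreducible $\fk$-module $\bigoplus_\mu\g_{\delta+\mu}$. Let $X_\pm\in\g_{\delta\pm\mu}$ with $\mu\ne0$, and $X=[X_+,X_-]\in\g_{2\delta}$. Since $2\mu$ is not a root, the Jacobi identity gives
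\[
G(X,X)=-(\delta+\mu,\delta-\mu)\,G(X_+,X_+)\,G(X_-,X_-)>0.
\]
Formula \eqref{eq:ak} and Lemma~\ref{lem:inv} now give the following table.
\[
\begin{array}{c|cccc}
\beta&\text{root of }\fk&2\delta&\text{isotropic}&\delta\\\hline
\sgn c&1&(-1)^{n-1}&1&(-1)^{(n-1)/2}\\
\ell_C(y)-\ell_C(y^\beta)&1&2n-1&1&n
\end{array}
\]
In each column, $\sgn c=\ii^{\,\ell_C(y)-\ell_C(y^\beta)-1}$.

For $\gamma\in\Sigma(C)$, the number $(\tau,\gamma)$ is small and negative on the wall. Hence
\[
\sgn(z+\tau,\gamma)\,\ii^{[z\perp\gamma]}=\ii^{\,\sgn(z,\gamma)-1}
\]
for any real $z$. Also $\ell(z)-\ell_C(z)=\sum_{\gamma\in\Sigma(C)}\ve(\gamma)\sgn(z,\gamma)$. Substituting in \eqref{eq:J} gives $\sgn(J)\,\ii^a=\ii^{\,\ell(y)-\ell(y^\beta)-1}$.

In particular $\ell(y)-\ell(y^\beta)$ is an integer congruent to $a+1$ modulo $2$. The statement on degrees follows by induction from \eqref{eq:grwall}, since the generators of $e_x\nabla(y)$ have the degrees of generators of $e_x\nabla(y)/e_x\Delta(y)$ for $x\ne y$.
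\end{proof}

\subsection{Paths}
Fix a convex order. A \emph{path} from $y$ is a sequence $y=y_0,\dots,y_N$ in which $y_j$ is obtained from $y_{j-1}$ by zero or more steps $z\mapsto z^{\beta_j}$. Its \emph{score} is $\sum_j\ve(\beta_j)[y_{j-1}\perp\beta_j]$.

\begin{lem}\label{lem:path}
For each $y\in E$ there is a convex order such that every path from $y$ has score at least $\kappa(y)$.
\end{lem}

\begin{proof}
Write $y=b\delta+\nu$, with $\nu$ in the span of the roots of $\fk$. Let $u_0$ be a generic dominant weight of $\fk$, and $u=\nu-\eta u_0$ with $\eta>0$ small. For $T\gg0$ take a gallery through the chambers of
\[
u_0-T\delta,\qquad u-T\delta,\qquad u+T\delta,\qquad-u_0+T\delta.
\]
Its first part crosses the positive roots $\gamma$ of $\fk$ with $(\nu,\gamma)\le0$. None of them is active for $y$. So every path stays at $y$ and collects the whole contribution of $\fk$ to $\kappa(y)$. The third part crosses only roots of $\fk$, and adds a nonnegative score.

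In the second part, follow the straight segment. It crosses the walls of the $\delta+\mu$ in increasing order of $(u,\mu)$, and the wall of $\delta$ in the position of $\mu=0$. This order refines the order by $(\nu,\mu)$. Let $r$ be the number of weights $\mu\ne0$ with $(\nu,\mu)=b$; they give the isotropic roots in $\Sigma$ orthogonal to $y$. Let $r_0=1$ if $b=0$ and $\g\ne G(3)$, and $r_0=0$ otherwise. We must show that the second part scores at least $r_0-r$. Equality holds for a path that stays at $y$. For any other path, consider its first move.

Suppose that it occurs at the wall of $\delta$. Then $b>0$, and the path moves to $-b\delta+\nu$. Earlier walls have $(\nu,\mu)\le0<b$, and later walls have $(\nu,\mu)\ge0>-b$. So the score is $0\ge r_0-r$.

Suppose that it occurs at an isotropic root $\delta+\mu$. Then $(\nu,\mu)=b$, and the path moves to $z=y-k(\delta+\mu)$ with $k\ge1$. For a later isotropic root $\delta+\mu'$,
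\[
(z,\delta+\mu')=(\nu,\mu')-b+k\big(1-(\mu,\mu')\big)>0.
\]
If the wall of $\delta$ comes later, then $b\le0$ and $z_\delta<0$, so this wall is neither active for $z$ nor orthogonal to it. The path therefore neither moves nor scores again in this part. Its score is at least $r_0-r$, unless perhaps $r_0=1$ and the wall of $\delta$ comes later. In that case, the symmetry $\mu\mapsto-\mu$ shows that $r\ge2$ and that the path has met at most $r/2$ isotropic roots orthogonal to $y$. Its score is then at least $-r/2\ge1-r$.
\end{proof}

\subsection{Extensions between Verma modules}
For a finitely generated graded $A$-module $M$ put
\[
\partial(M)=\inf\{n+j\mid\Ext_A^n(\Delta(x),M)\text{ is nonzero in degree $j$ for some }x\}.
\]
Then $\partial(M\langle k\rangle)=\partial(M)+k$ and $\partial(\nabla(y))=0$. For an exact sequence $0\to M'\to M\to M''\to0$,
\begin{equation}\label{eq:les}
\partial(M')\ge\min\{\partial(M),\partial(M'')+1\},\qquad
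\partial(M'')\ge\min\{\partial(M),\partial(M')-1\}.
\end{equation}
In particular, dividing by a regular element of degree $2$ does not decrease $\partial$.

\begin{prop}\label{prop:van}
We have $\partial(\Delta(y))\ge0$ for all $y\in I$.
\end{prop}

\begin{proof}
Let $C\xrightarrow{\beta}C'$ with $\beta$ active for $z$. By \eqref{eq:grwall} and \eqref{eq:les},
\[
\partial(\Delta^C(z))\ge\min\big\{\partial(\Delta^{C'}(z)),\ a+\partial(\Delta^C(z^\beta)),\ a+1+\partial(\Delta^{C'}(z^\beta))\big\}.
\]
Put $\partial^C(z)=\partial(\Delta^C(z))-\kappa^C(z)$. By \eqref{eq:a} and induction on $z$,
\[
\partial^C(z)\ge\ve(\beta)[z\perp\beta]+\min_{z'}\partial^{C'}(z'),
\]
where $z'$ runs over the weights obtained from $z$ by zero or more $\beta$-steps. This also holds, with $z'=z$, when $\beta$ is not active.

Apply this along the gallery of Lemma~\ref{lem:path}. At its end $\partial^{-C_+}(z)\ge-\kappa(z)$, and $\kappa(z)=\kappa(y)$ by Lemma~\ref{lem:inv}. So $\partial(\Delta(y))$ is at least the minimal score minus $\kappa(y)$.
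\end{proof}

\section{Character formulas}\label{sec:char}

\subsection{Hodge--Riemann relations}
Let $p^C_{x,y}(v)$ be the graded rank of $e_x\Delta^C(y)$. For $C\xrightarrow{\beta}C'$ with $\beta$ active for $y$, \eqref{eq:grwall} gives
\begin{equation}\label{eq:rec}
p^{C'}_{x,y}-p^C_{x,y}=v^a\big(v^{-1}p^C_{x,y^\beta}-v\,p^{C'}_{x,y^\beta}\big).
\end{equation}
By duality, $p^{-C_+}_{x,y}(v)=p^{C_+}_{x,y}(v^{-1})$.

We now specialize $R\to\R[t]$ by $\tau\mapsto t\xi$, keeping the notation. Put
\[
V_{x,y}=e_x\Delta(y)\subset W_{x,y}=e_x\nabla(y),\qquad H_{x,y}=W_{x,y}/V_{x,y}.
\]
Taking the coefficient of $t^{-1}$ in the form pairs the degrees $-k-1$ and $k-1$ of $H_{x,y}$ perfectly. Let $\Pi_k$ be the space of $w\in W_{x,y}$ of degree $-k-1$ with $t^{k+1}w\in V_{x,y}$. For $x<y$ consider the following statements.
\begin{itemize}
\item[$\mathrm{HL}(x,y)$:] For all $k\ge0$, multiplication by $t^k$ maps the degree $-k-1$ part of $H_{x,y}$ bijectively onto the degree $k-1$ part.
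\item[$\mathrm{HR}(x,y)$:] In addition, the form on $\Pi_k$ is $\omega_{x,y}\,\ii^{-k-1}t^{-k-1}$ times a positive definite form.
\end{itemize}
Since $V_{x,y}\subset tW_{x,y}$, the statement $\mathrm{HL}(x,y)$ implies
\begin{equation}\label{eq:prim}
W_{x,y}=\bigoplus_{k\ge0}\R[t]\otimes\Pi_k,\qquad V_{x,y}=\bigoplus_{k\ge0}t^{k+1}\R[t]\otimes\Pi_k.
\end{equation}
The summands are orthogonal for degree reasons. For $x=y$ the same holds with the single summand $\Pi_{-1}=\R v_y$.

\begin{thm}\label{thm:HR}
The statement $\mathrm{HR}(x,y)$ holds for all $x<y$ in $I$.
\end{thm}

We prove three lemmas first. In them we assume that $\mathrm{HL}$ holds for all pairs in $I$.

\begin{lem}\label{lem:kos}
The algebra $A$ is nonnegatively graded, with $A_0=\bigoplus_x\R e_x$. In a minimal graded projective resolution $P^\bullet$ of $\Delta(x)$, the term $P^n$ is generated in degree $n$.
\end{lem}

\begin{proof}
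By \eqref{eq:prim}, $V_{x,y}$ lives in positive degrees for $x\ne y$. The filtration of $A$ with layers $\Delta(y)\otimes\Delta(y)$ gives the first claim. It follows that $P^n$ is generated in degrees at least $n$.

Let $L(z)$ be the simple top of $\Delta(z)$. The radical of $\Delta(z)/t\Delta(z)$ has composition factors $L(z')\langle k\rangle$ with $z'<z$ and $k\ge1$. Proposition~\ref{prop:van}, \eqref{eq:les} and induction on $z$ give $\partial(L(z))\ge0$. This says that $P^n$ is generated in degrees at most $n$.
\end{proof}

\subsection{The Casimir element}
Assume also that $I$ has a smallest element $x$. Write the differentials of $P^\bullet$ as matrices $d_1,d_2,\dots$ with entries of degree one. Thus $d_1$ is a column, $d_{n+1}d_n=0$, and every row $r$ with $rd_n=0$ is a left $A$-combination of the rows of $d_{n+1}$. For $n\ge1$ the summands of $P^n$ are of the form $Ae_z$ with $z>x$. A superscript $\sigma$ denotes the transpose with $\sigma$ applied to the entries.

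The Casimir element acts on $M(y)$ by $(y+\tau,y+\tau)-(\rho,\rho)$, and $(y,y)$ is constant on the block. So $A$ has a central $\sigma$-invariant element $\mathsf c$ of degree two that acts on each $\Delta(y)$ by $(y-x,\xi)\,t$.

\begin{lem}\label{lem:cas}
There are real symmetric matrices $\Gamma_1,\Gamma_2$, block diagonal with one block $\Gamma_{n,z}$ for each $z>x$, such that
\begin{equation}\label{eq:cas}
\mathsf c\,e_x=d_1^\sigma\Gamma_1d_1,\qquad
\mathsf c\,\Gamma_1=\Gamma_1d_1d_1^\sigma\Gamma_1+d_2^\sigma\Gamma_2d_2.
\end{equation}
\end{lem}

\begin{proof}
For $z>x$, the entries of $d_1$ span $e_zA_1e_x$, because $e_z\Delta(x)=0$. Since $\mathsf c$ kills $\Delta(x)$, we get $\mathsf ce_x=d_1^\sigma\Gamma_1d_1$ for some matrix $\Gamma_1$ of degree zero. We may symmetrize it.

Put $\Theta=\mathsf c\Gamma_1-\Gamma_1d_1d_1^\sigma\Gamma_1$. Then $\Theta^\sigma=\Theta$ and $\Theta d_1=0$, so $\Theta=Xd_2$ with $X$ of degree one. From $d_1^\sigma Xd_2=0$ we obtain $d_1^\sigma X=d_1^\sigma Yd_3$ with $Y$ of degree zero. Replacing $X$ by $X-Yd_3$, we may assume that $X^\sigma d_1=0$. Then $X=d_2^\sigma\Gamma_2$ with $\Gamma_2$ of degree zero, and we symmetrize again.
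\end{proof}

Fix $w>x$ and put $c=(w-x,\xi)>0$. The complex $W^\bullet=\Hom_A(P^\bullet,\nabla(w))$ is exact, and it is split over $\R[t]$. Each $W^n$ is a sum of copies of spaces $W_{z,w}$. So \eqref{eq:prim} gives $W^n=\bigoplus_{k\ge-1}\R[t]\otimes\Pi^n_k$, with $\Pi^0_{-1}=0$.

An element of $A_1$ preserves $\Delta(w)$ and has degree one. By \eqref{eq:prim}, it therefore maps $\Pi_k$ into $\Pi_{k-1}\oplus t\Pi_{k+1}$. Hence the differential is
\[
d=d_++t\,d_-,\qquad d_+:\Pi^n_k\to\Pi^{n+1}_{k-1},\quad d_-:\Pi^n_k\to\Pi^{n+1}_{k+1}.
\]
We have $d_-^2=0$. The complex $(\Pi^\bullet,d_+)$ is $W^\bullet/tW^\bullet$, so it is exact.

Put $\Gamma_0=1$. For $n\le2$ define a real quadratic form $\mathsf Q$ on $\Pi^n_k$ by
\[
\langle u,\Gamma_nu\rangle=\omega_{x,w}\,\ii^{-n-k-1}\,\mathsf Q(u)\,t^{-k-1}.
\]
The power of $\ii$ in front is real whenever $\Pi^n_k\ne0$, by Lemma~\ref{lem:sign}. The form $\mathsf Q$ is nondegenerate on $\Pi^0_k$. So $d_\pm$ have adjoints $d_\pm^*$ from $\Pi^1$ to $\Pi^0$, and $d_1^\sigma\Gamma_1$ acts as $-d_-^*+t\,d_+^*$. Evaluating \eqref{eq:cas} on $u\in\Pi^0_k$ and $b\in\Pi^1_k$ gives
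\begin{align}
c\,\mathsf Q(u)&=\mathsf Q(d_+u)-\mathsf Q(d_-u),\label{eq:L0}\\
c\,\mathsf Q(b)&=\mathsf Q(d_+b)-\mathsf Q(d_-b)+\mathsf Q(d_+^*b)-\mathsf Q(d_-^*b).\label{eq:L1}
\end{align}

Call $\Gamma_{n,z}$ \emph{positive} if $\omega_{x,z}^{-1}\,\ii^n\,\Gamma_{n,z}$ is positive definite. For $z=w$ this means that $\mathsf Q>0$ on $\Pi^n_{-1}$. Since $\omega_{x,z}\,\omega_{z,w}=\omega_{x,w}$, we have the following for $n=1,2$.
\begin{itemize}
\item[$(**)$] If $\Gamma_{n,z}$ is positive and $\mathrm{HR}(z,w)$ holds for all $x<z<w$, then $\mathsf Q>0$ on $\Pi^n_k$ for all $k\ge0$.
\end{itemize}

\begin{lem}\label{lem:pos}
If $\mathrm{HR}(z,z')$ holds for all $z<z'\le w$, then $\Gamma_{1,w}$ and $\Gamma_{2,w}$ are positive.
\end{lem}

\begin{proof}
By induction on $w$ we may use $(**)$. By exactness, $d_+$ maps $\Pi^n_0$ onto $\Pi^{n+1}_{-1}$. For $0\ne u\in\Pi^0_0$, equation \eqref{eq:L0} gives $\mathsf Q(d_+u)=c\,\mathsf Q(u)+\mathsf Q(d_-u)>0$. So $\Gamma_{1,w}$ is positive.

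Every nonzero element of $\Pi^2_{-1}$ is $d_+b$ for some $b\in\Pi^1_0$ orthogonal to $d_+\Pi^0_1$. Then $d_+^*b=0$, and $d_-^*b\in\Pi^0_{-1}=0$. Equation \eqref{eq:L1} gives $\mathsf Q(d_+b)=c\,\mathsf Q(b)+\mathsf Q(d_-b)>0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:HR}}
By induction on $|I|$ we may assume that $I$ is the interval from $x$ to $y$ in the block, and that $\mathrm{HR}$ holds for all other pairs in $I$. Put $c=(y-x,\xi)>0$.

\emph{Step 1: $\mathrm{HL}(x,y)$.} Apply Lemmas~\ref{lem:kos}--\ref{lem:pos} to the algebra $A'$ of $I\setminus\{y\}$. We obtain a column $d_1$ and a matrix $\Gamma_1$ with positive blocks. The quotient $H=\nabla(y)/\Delta(y)$ is an $A'$-module, so $d_1$ defines a map of degree one
\[
d:H_{x,y}\longrightarrow H^1=\Hom_{A'}(P^1,H).
\]
Its kernel is $\Hom_A(\Delta(x),H)$. Proposition~\ref{prop:van} and \eqref{eq:les} give $\partial(H)\ge-1$. Hence $d$ is injective in degrees at most $-2$.

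Suppose that $h\in H_{x,y}$ is nonzero of degree $-k-1$, with $k\ge1$ and $t^kh=0$. Then $dh$ is a nonzero element of degree $-k$ killed by $t^k$. The space $H^1$ is a sum of copies of $H_{z,y}$ with $x<z<y$. By $\mathrm{HR}(z,y)$ and the positivity of $\Gamma_1$, the coefficient of $t^{-1}$ in $\langle dh,\Gamma_1t^{k-1}dh\rangle$ is nonzero. By \eqref{eq:cas} it equals the coefficient of $t^{-1}$ in $c\langle h,t^kh\rangle$, which is zero. So $t^k$ is injective in degree $-k-1$, and it is bijective by duality.

\emph{Step 2: $\mathsf Q>0$ on $\Pi^0_k$ for $k\ge1$.} The three lemmas now apply to $A$ itself. Take $w=y$. By Lemma~\ref{lem:pos} and $(**)$, $\mathsf Q>0$ on $\Pi^1_l$ and $\Pi^2_l$ for all $l\ge0$. We use descending induction on $k$, so we assume that $\mathsf Q>0$ on $\Pi^0_{k+2}$.

Put $N=d_-^*d_-$ on $\Pi^0_k$. By \eqref{eq:L0}, $\mathsf Q((c+N)u,u)=\mathsf Q(d_+u)$. This form is positive definite, because $d_+$ is injective on $\Pi^0_k$, and $N$ is self-adjoint for it. So $N$ has a $\mathsf Q$-orthogonal basis of eigenvectors with real eigenvalues. If $Nu=\vartheta u$ and $u\ne0$, then $(c+\vartheta)\,\mathsf Q(u)>0$. It remains to show that $c+\vartheta\ge0$.

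This is clear if $\vartheta=0$. Otherwise $b=d_-u\in\Pi^1_{k+1}$ is nonzero. It satisfies $d_-b=0$ and $\mathsf Q(d_-^*b)=\vartheta\,\mathsf Q(b)$. Equation \eqref{eq:L1} becomes
\[
(c+\vartheta)\,\mathsf Q(b)=\mathsf Q(d_+b)+\mathsf Q(d_+^*b).
\]
The right side is nonnegative, since $d_+b\in\Pi^2_k$ and $d_+^*b\in\Pi^0_{k+2}$.

\emph{Step 3: $\mathsf Q>0$ on $\Pi^0_0$.} This space is zero unless $\ell(y)-\ell(x)$ is odd, so assume that it is odd. Return to the forms over $R$. Let $s^C_z$ be the signature of the form on $e_x\Delta(z)$ at any point of the chamber $C$. This is well defined by \eqref{eq:det}. Put
\[
D^C_z=s^C_z-\omega_{x,z}\,p^C_{x,z}(-\ii).
\]

Let $C\xrightarrow{\beta}C'$. If $\beta$ is not active for $z$, then $D^{C'}_z=D^C_z$. Suppose that it is active. At a generic point of the wall the form degenerates to first order only. The form induced on its radical is $J$ times the nondegenerate part of the form on $e_x\Delta(z^\beta)$ at that point. The signature of the latter is $\frac12(s^C_{z^\beta}+s^{C'}_{z^\beta})$. Hence
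\[
s^{C'}_z-s^C_z=-\sgn(J)\big(s^C_{z^\beta}+s^{C'}_{z^\beta}\big).
\]
By \eqref{eq:rec} at $v=-\ii$ and Lemma~\ref{lem:sign}, the numbers $\omega_{x,z}\,p^C_{x,z}(-\ii)$ satisfy the same relation. So the $D^C_z$ satisfy it too.

For $z<y$ we have $D^{C_+}_z=0$ by $\mathrm{HR}(x,z)$. Induction on $z$ then gives $D^C_z=0$ for all $C$ and all $z<y$. It follows that $D^C_y$ does not depend on $C$. On the other hand, $e_x\Delta(y)$ lives in odd degrees. So both terms of $D^C_y$ change sign when $C_+$ is replaced by $-C_+$. Therefore $D^{C_+}_y=0$, that is,
\[
\sum_k\omega_{x,y}\,\ii^{-k-1}\big(\operatorname{signature}(\mathsf Q|_{\Pi^0_k})-\dim\Pi^0_k\big)=0.
\]
The terms with $k\ge1$ vanish by Step 2. Hence so does the term with $k=0$. \qed

\subsection{Proof of Theorem~\ref{thm:main}}
By Proposition~\ref{prop:real} we may assume that we are in the real case. For $x\le y$ in one block, let $p_{x,y}=p^{C_+}_{x,y}$, computed in any $I$ that contains $x$ and $y$. Put $p_{x,y}=0$ for all other pairs. By Theorem~\ref{thm:HR} and \eqref{eq:prim}, $p_{y,y}=1$ and $p_{x,y}\in v\Z_{\ge0}[v]$ for $x<y$. The same formula shows that
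\[
V_{x,y}\cap t^kW_{x,y}+tV_{x,y}
\]
is the sum of $tV_{x,y}$ and the part of $V_{x,y}$ of degree at least $k$. So the Jantzen filtration is the filtration by degree, and $p_{x,y}$ is the polynomial in (2). In particular it does not depend on $I$.

Fix $x$ and $C$, and consider the linear form $\varphi^C:m_z\mapsto v^{-\kappa^C(z)}p^C_{x,z}$. Solving \eqref{eq:rec} for $p^{C'}$ gives $\varphi^{C'}=\varphi^C\circ R_\beta$ whenever $C\xrightarrow{\beta}C'$. Along any gallery from $C_+$ to $-C_+$ this yields
\[
\varphi^{C_+}(\overline{m_y})=p_{x,y}(v^{-1}).
\]
Define $\mathbf l_x$ by inverting the relations $m_y=\sum_xp_{x,y}\mathbf l_x$. The last display says that $\overline{m_y}=\sum_xp_{x,y}(v^{-1})\,\mathbf l_x$. So \eqref{eq:bar} fixes every $\mathbf l_x$. It is therefore an involution, independent of the order. The $\mathbf l_y$ have the required form. They are unique, because a maximal term in the difference of two candidates would have a bar-invariant coefficient in $v\Z[v]$.

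Part (1) follows by putting $v=1$, together with BGG reciprocity and Soergel duality \cite{Soe98,Br04}.

By Lemma~\ref{lem:kos}, the standard modules of $A/\m A$ have linear projective resolutions, and by $\sigma$ the same holds for right modules. A graded quasi-hereditary algebra with this property is Koszul \cite{ADL03}. This proves (4). A Koszul algebra is generated in degree one over its degree zero part, so the filtration of a standard module by degree is its radical filtration. Taking $I$ to contain all composition factors of $M_y$ completes the proof of (2).

Finally, the groups $\Ext^k_\OO(M_x,L_y)$ can be computed in $\OO_I$ when $x,y\in I$. The graded Euler characteristic of the linear resolution of $\Delta(x)$ shows that the matrix with entries $\sum_k(-v)^k\dim\Ext^k_\OO(M_x,L_y)$ is inverse to $(p_{x,y})$. This is (3). \qed

\end{document}
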